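\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\La}{\Lambda}
\newcommand{\Lin}{\Lambda^{\rm in}}
\newcommand{\Lout}{\Lambda^{\rm out}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\scal}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Localization uniformly in the particle number]{Localization uniformly in the particle number\\ for gapless disordered lattice gases}
\author{Claude}
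\date{Autonomous unpublished manuscript}

\begin{abstract}
We study interacting fermions, bosons and quantum spins on $\Z^d$ in a random potential. We prove spectral and dynamical localization on the whole Fock space, in an energy interval at the bottom of the spectrum. Neither the interval nor the constants depend on the number of particles. No gap above the vacuum is assumed, so the interval may contain states with every number of particles. The result covers the repulsive Fermi--Hubbard and Bose--Hubbard models and the isotropic Heisenberg ferromagnet in a random field, in every dimension. It holds at low energy for every disorder, up to a power of the disorder when the disorder is large, and in any bounded interval for weak interactions between localized particles. Transition amplitudes decay as a stretched exponential in the symmetrized distance between configurations.
\end{abstract}

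\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Localization and the Number of Particles}

A single quantum particle in a random potential can be trapped for all times \cite{And}. Interacting particles can lend each other energy, so it is not clear that they remain trapped. Fleishman and Anderson \cite{FA} argued that short range interactions do not destroy localization at low energy, and this picture was developed much further in \cite{BAA}. An essential part of the prediction is that the localized region does not disappear when the number of particles grows.

For a fixed number $N$ of particles there is a well developed rigorous theory, initiated by Chulaevsky and Suhov \cite{CS} and by Aizenman and Warzel \cite{AW}, and extended in \cite{KN1,KN2,FW}. It proceeds by induction on $N$, and the constants deteriorate at each step. The required disorder, the admissible interaction strength, or the length of the energy interval is therefore chosen after $N$. These theorems do not provide any parameters for which all particle numbers are localized together. Moreover, decay is usually obtained in the Hausdorff distance, which allows charge to move between distant groups of particles. Decay in the stronger symmetrized distance was anticipated in \cite{AW}. It was proved for fixed $N$, under extra regularity assumptions on the single site distribution, in \cite{Ch,CS2}.

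Uniformity in $N$ has been achieved for the random XXZ chain in the Ising phase $\Delta>1$. Elgart, Klein and Stolz \cite{EKS} and Beaud and Warzel \cite{BW} treated the droplet spectrum. Elgart and Klein \cite{EK1,EK2} reached every fixed energy interval, at large disorder or large anisotropy. These works are one-dimensional and rely on a gap: each cluster of particles costs at least $1-\frac1\Delta$, so a fixed interval sees a bounded number of clusters. At the isotropic point $\Delta=1$ the gap closes. The ordinary Fermi and Bose gases have no such gap either. In these systems every interval $[0,E_*)$ contains states with arbitrarily many independently moving particles. To our knowledge it was not known whether any such interval is localized, however strong the disorder.

In this paper we prove that such intervals are localized, in every dimension. We also obtain decay in the symmetrized distance for every bounded single site density.

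The idea we take from \cite{EKS} is a way of disposing of large $N$. If the hopping is bounded relative to an operator that also bounds the Hamiltonian from below, then the Combes--Thomas estimate has a rate independent of $N$. A large deviation estimate then handles all particle numbers above a threshold tied to the length scale. In \cite{EKS} this dichotomy is used once, at the end of the proof. We use it at every step of a multiscale analysis in which the number of particles grows with the scale. No induction on $N$ is needed.

Our results concern bounded total energy. They make no claim about positive energy density, for which see \cite{Im,DGHP}, and they do not cover interactions with power law decay.

\subsection{The Main Result}

We write $|x|$ for the maximum norm on $\Z^d$, $B_r(x)=\{y:|y-x|\le r\}$, and $[A]_r=\bigcup_{x\in A}B_r(x)$. Let $a_{x,\sigma}$, with $x\in\Z^d$ and $\sigma\in\{1,\dots,q\}$, be the annihilation operators of bosons, of fermions, or of hard core bosons (spin-$\frac12$ lowering operators). Set $n_x=\sum_\sigma a_{x,\sigma}^*a_{x,\sigma}$ and $\cN=\sum_xn_x$. The Fock space is $\cF=\bigoplus_{N\ge0}\cF_N$, with occupation number basis $\phi_X$, and we write $\psi(X)=\scal{\phi_X,\psi}$. The Hamiltonian is
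\begin{gather}
H=T+U+\lambda\sum_x\omega_xn_x,\qquad \lambda>0,\\
T=\sum_{\langle x,y\rangle}\sum_\sigma(a_{x,\sigma}-a_{y,\sigma})^*(a_{x,\sigma}-a_{y,\sigma}),\qquad
U=u_1\cN+\sum_{x,y}u(x-y)\,n_x(n_y-\delta_{xy}),
\end{gather}
where $\langle x,y\rangle$ runs over nearest neighbor bonds. It is a direct sum of bounded operators $H_N$ on $\cF_N$.

We make three standing assumptions. The $\omega_x$ are independent and identically distributed in $[0,1]$, with a bounded density $\rho$. The interaction is real and even, with
\begin{equation}\label{decay}
|u_1|\le u_0,\qquad |u(x)|\le u_0e^{-\sqrt{|x|}}.
\end{equation}
Finally, the Hoffmann-Ostenhof inequality (cf.\ \cite{HO}) holds in each sector:
\begin{equation}\label{stab}
\scal{\psi,(T+U)\psi}\ge\sum_{\langle x,y\rangle}\bigl(\|n_x^{1/2}\psi\|-\|n_y^{1/2}\psi\|\bigr)^2.
\end{equation}

If $U\ge0$, then \eqref{stab} is the triangle inequality. This includes the repulsive Hubbard models and screened Coulomb repulsion. The XXZ ferromagnet
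\[
T+U=\tfrac12\sum_{\langle x,y\rangle}\bigl(\Delta(1-\sigma^3_x\sigma^3_y)-\sigma^1_x\sigma^1_y-\sigma^2_x\sigma^2_y\bigr),\qquad\Delta\ge1,
\]
is also included. It is the hard core gas with $q=1$, $u_1=2d(\Delta-1)$, and $u=-\Delta$ on the neighbors of the origin. To check \eqref{stab} it suffices to take $\Delta=1$. Let $\psi_{ij}$ be the component of $\psi$ with $n_x=i$ and $n_y=j$, viewed as a state of the other sites. The bond $\langle x,y\rangle$ contributes $\|(\psi_{10},\psi_{11})-(\psi_{01},\psi_{11})\|^2$, and the triangle inequality applies again.

Suppose $u_1=0$ and $0\in\operatorname{supp}\rho$. Placing the particles in distant regions where the potential is small, one sees that almost surely $[0,4d]\subset\sigma(H_N)$ for \emph{every} $N\ge1$. This is the gapless situation we have in mind.

If $X$ and $Y$ have their particles at $x_1,\dots,x_N$ and $y_1,\dots,y_N$, their symmetrized distance is
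\[
\dist_S(X,Y)=\min_\pi\max_i|x_i-y_{\pi(i)}|,
\]
with the minimum over permutations. It ignores the labels $\sigma$. For $\La\subset\Z^d$ let $Q_\La$ be the projection onto $\cF_\La$, the span of the configurations with all particles in $\La$. We abbreviate $Q_r=Q_{B_r(0)}$. Let $H_\La=Q_\La HQ_\La$, acting on $\cF_\La$, and let $H_{\La,N}$ be its part in the $N$-particle sector $\cF_{\La,N}$.

Let $h$ be the one-particle Anderson Hamiltonian, with quadratic form
\[
\scal{f,hf}=\sum_{\langle x,y\rangle}|f(x)-f(y)|^2+\lambda\sum_x\omega_x|f(x)|^2,
\]
and let $h_\La$ be its compression to $\ell^2(\La)$. We call $h$ \emph{completely localized} if there are $C_1,m>0$ such that
\begin{equation}\label{onep}
\E\sup_t\bigl|\scal{\delta_x,e^{-ith_\La}\delta_y}\bigr|\le C_1e^{-m|x-y|}\quad\text{for all finite $\La$ and } x,y\in\La.
\end{equation}
This holds for $d=1$ and all $\lambda>0$ \cite{KS}, and for every $d$ when $\lambda$ is large \cite{Ai}.

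Set $I=[0,E_*)$, let $\mathcal B_I$ be the set of Borel functions with $|f|\le\chi_I$, and let $\gamma=\frac1{400}$.

\begin{theorem}[Localization in Fock space]\label{thm:main}
Let $d\ge1$, and consider any one of the following regimes.
\begin{enumerate}[\rm(a)]
\item \emph{Low energy:} $\lambda>0$ is arbitrary and $E_*\le E_0$, where $E_0=E_0(d,q,u_0,\rho,\lambda)>0$.
\item \emph{Large disorder:} $\lambda\ge\lambda_1(d,q,u_0,\rho)$ and $E_*=\lambda^{1/(900d)}$.
\item \emph{Weak interaction:} the particles are bosons or fermions, $h$ is completely localized, $E_*$ is arbitrary, and $u_0\le u_*$, where $u_*=u_*(d,q,\rho,\lambda,C_1,m,E_*)>0$.
\end{enumerate}
Then there is a constant $C<\infty$ such that, for all $N$ and all $N$-particle configurations $X,Y$,
\begin{equation}\label{main1}
\E\sup_{f\in\mathcal B_I}\bigl|\scal{\phi_X,f(H)\phi_Y}\bigr|\le Ce^{-\dist_S(X,Y)^\gamma},
\end{equation}
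and, in the operator norm of $\cF$,
\begin{equation}\label{main2}
\E\sup_{f\in\mathcal B_I}\norm{(1-Q_{2r})f(H)Q_r}\le Ce^{-r^\gamma}\quad\text{for all }r\in\N.
\end{equation}
Almost surely $H$ has pure point spectrum in $I$, with a complete set of eigenvectors satisfying $\norm{(1-Q_{2r})\psi}\le C_\psi e^{-r^\gamma/2}$.
\end{theorem}

The choice $f(E)=e^{-itE}\chi_I(E)$ in \eqref{main2} gives dynamical localization. If a state with any number of particles starts in a ball, then its component in $I$ stays near that ball for all times. In finite volume we can describe all eigenstates in $I$ at once.

\begin{theorem}[Eigenstates in finite volume]\label{thm:finite}
In each regime of Theorem~\ref{thm:main} there is $C<\infty$ with the following property. Let $R\ge1$ and $|\La|\le e^{R^\gamma}$. With probability at least $1-Ce^{-R^\gamma}$, for every $N\ge1$ and every normalized eigenvector $\psi$ of $H_{\La,N}$ with eigenvalue in $I$, there is a configuration $X$ with
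\[
\sum_{Y:\ \dist_S(X,Y)\ge R}|\psi(Y)|^2\le e^{-R^{1/10}}.
\]
\end{theorem}

Thus every particle is confined to within a power of $\log|\La|$. We have not optimized the exponents. For fixed $N$, in $N$-dependent parameter regions, \cite{AW} gives true exponential decay in the Hausdorff distance.

\section{Strategy}

\subsection{Results for Fixed Particle Number}

The technical core of the paper is a bound on eigencorrelators in which $N$ may grow with the distance.

\begin{theorem}[Eigencorrelators]\label{thm:cor}
In each regime of Theorem~\ref{thm:main} there is $R_0<\infty$ with the following property. Let $R\ge R_0$ and $1\le N\le R^{1/80}$. Let $X,Y$ be $N$-particle configurations in a finite set $\La$, with $\dist_S(X,Y)\ge R$. Outside an event of probability at most $e^{-R^{1/10}}$,
\begin{equation}\label{cor}
\sum_\psi|\psi(X)\psi(Y)|\le e^{-R^{1/10}}
\end{equation}
for every orthonormal family of eigenvectors $\psi$ of $H_{\La,N}$ with eigenvalues in $I$.
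\end{theorem}

Larger particle numbers are controlled by the one-particle ground state energy $\eps_\La=\inf\sigma(h_\La)$. Applying \eqref{stab} with $f(x)=\|n_x^{1/2}\psi\|$ gives
\begin{equation}\label{lower}
H_{\La,N}\ge N\eps_\La\ge0.
\end{equation}
The off-diagonal part of $H_N$ moves one particle across one bond, and we call it the hopping. The matrix of absolute values of its entries has norm at most $2dN$. For bosons this matrix is the second quantized adjacency operator, and in the other cases its row sums are at most $2dN$. Hence
\begin{equation}\label{hop}
\text{any part of the hopping has norm at most }2dN.
\end{equation}
We also note that $\dim\cF_{\La,N}\le(q|\La|)^N$ and that $|U|\le u_0N^2$ on $\cF_N$.

Let $\Pi_A$ project onto the configurations with at least one particle in $A$, and put
\[
\Pi_z=\Pi_{\{z\}},\qquad P_{z,L}=1-\Pi_{B_L(z)},\qquad G_{\La,N}(E)=(H_{\La,N}-E)^{-1}.
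\]
A norm involving $G_{\La,N}(E)$ is taken to be infinite if $E$ is an eigenvalue. We will often use that $\norm{K\Pi_A}\le\sum_{z\in A}\norm{K\Pi_z}$ for any operator $K$.

Both \eqref{lower} and \eqref{hop} are linear in $N$. This gives the following analogue of \cite[Proposition~4.1]{EKS}, with $\cN$ in the role played there by the number of clusters.

\begin{theorem}[Combes--Thomas bounds]\label{thm:CT}
Let $\eps>0$, $\eta=\min\{1,\sqrt{\eps/(8d)}\}$, and $N,L\in\N$.
\begin{enumerate}[\rm(i)]
\item If $\La$ is finite, $\eps_\La\ge\eps$ and $E\le N\eps/2$, then for all $z\in\La$
\begin{equation}\label{CT1}
\norm{\Pi_zG_{\La,N}(E)P_{z,L}}\le\tfrac4{N\eps}\,e^{-\eta L}.
\end{equation}
\item Let $\La\subset\Z^d$ be arbitrary, $A\subset\La$ finite, and $D=\La\cap[A]_{L+1}$. If $\eps_D\ge\eps$ and $E_*\le N\eps/2$, then
\begin{equation}\label{CT2}
\norm{\chi_I(H_{\La,N})Q_A}\le8d\,|D|\,\eps^{-1}e^{-\eta L}.
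\end{equation}
\end{enumerate}
\end{theorem}

The hypothesis on $\eps_\La$ is supplied by a crude Lifshitz tail bound.

\begin{lemma}\label{lem:Lif}
For $\lambda_0>0$ there is $c=c(\rho,\lambda_0)>0$ such that, for all $\lambda\ge\lambda_0$, finite $\La$ and $\eps>0$,
\begin{equation}\label{Lif}
\P\{\eps_\La<\eps\}\le2|\La|\,e^{-c/\sqrt\eps}.
\end{equation}
\end{lemma}

The multiscale analysis controls the amplitude for a particle to reach the center of an initially empty ball. This quantity was introduced for the XXZ chain in \cite{EK1}. Fix
\[
\kappa=\tfrac1{40},\qquad\zeta=\tfrac18.
\]
For $L\in\N$, let $\mathsf P(L)$ be the following statement: whenever $|\La|\le e^{L^\kappa}$, $1\le N\le L^\kappa$, $z\in\La$ and $E\le E_*$,
\begin{equation}\label{PL}
\P\Bigl\{\norm{\Pi_zG_{\La,N}(E)P_{z,L}}>e^{-\sqrt L}\Bigr\}\le e^{-L^\zeta}.
\end{equation}
Negative energies are allowed here.

\begin{theorem}[Multiscale estimate]\label{thm:MSA}
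In each regime of Theorem~\ref{thm:main}, $\mathsf P(L)$ holds for all sufficiently large $L$.
\end{theorem}

\subsection{Outline of Contents}

In Section~\ref{sec:Fock} we derive Theorems~\ref{thm:main} and~\ref{thm:finite} from the results just stated. Theorem~\ref{thm:CT} and Lemma~\ref{lem:Lif} are proved in Section~\ref{sec:CT}. Section~\ref{sec:Weg} contains a Wegner estimate that needs no monotonicity, and so applies to differences of eigenvalues.

Theorem~\ref{thm:MSA} is proved in Section~\ref{sec:MSA}, within the general framework of \cite{FS,DK}. To pass from scale $\sqrt M$ to scale $M$, we follow a particle that crosses many concentric shells. Near each point of a shell we cut a small ball out of the system. The particles outside the ball then only shift the energy of those inside, a device used in \cite{CS}. If the ball contains few particles we apply the estimate from the previous scale. If it contains many, we apply \eqref{CT1} and \eqref{Lif}.

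The difficulty is that nothing prevents an outside particle from entering the ball. We do not try to show that this is unlikely. We enlarge the ball and start again with one more particle inside, which can happen at most $N$ times. This recursion replaces the induction on $N$.

Section~\ref{sec:cor} turns the fixed energy estimate \eqref{PL} into Theorem~\ref{thm:cor}.

\section{Localization in Fock space}\label{sec:Fock}

In this section constants may depend on all parameters of the model and on $E_*$. They never depend on $N$, $\La$, or the configurations.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal C(X,Y)\le1$ be the supremum in \eqref{main1}, and let $R=\dist_S(X,Y)$. Then $\mathcal C(X,Y)$ is the total variation on $(-\infty,E_*)$ of the spectral measure of the pair $\phi_X,\phi_Y$. Hence it equals the supremum over continuous $f$ with $|f|\le1$ and compact support in that open set. As $\La\uparrow\Z^d$, the operators $H_{\La,N}$ converge strongly and boundedly to $H_N$. So Theorem~\ref{thm:cor} and Fatou's lemma give
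\begin{equation}\label{few}
\E\,\mathcal C(X,Y)\le2e^{-R^{1/10}}\quad\text{if }R\ge\max\{R_0,N^{80}\}.
\end{equation}

For large $N$ apply \eqref{CT2} with $\La=\Z^d$, $L=N$, $\eps=N^{-1/2}$, and $A$ the set of sites occupied in $X$. Then $|D|\le N(2N+3)^d$. By \eqref{Lif}, $\eps_D\ge\eps$ outside an event of probability $2|D|e^{-cN^{1/4}}$. Therefore
\[
\E\,\mathcal C(X,Y)\le\E\norm{\chi_I(H)\phi_X}\le Ce^{-N^{1/5}},
\]
and after increasing $C$ this holds for all $N$. If $R<N^{80}$, then $N^{1/5}>R^\gamma$. Together with \eqref{few}, this proves \eqref{main1}.

To prove \eqref{main2} we may take $r$ large. Apply \eqref{CT2} with $A=B_r(0)$, $L=r$ and $\eps=r^{-1/160}$. Outside one event of probability $Cr^de^{-cr^{1/320}}$, we get $\norm{\chi_I(H_N)Q_r}\le e^{-\sqrt r}$ for all $N>r^{1/80}$ simultaneously.

On the remaining sectors we bound the norm by the sum of $\mathcal C(X,Y)$ over $X$ inside $B_r(0)$ and $Y$ not inside $B_{2r}(0)$. If the farthest particle of $Y$ is at distance $s>2r$ from the origin, then $\dist_S(X,Y)>s/2>r\ge N^{80}$. There are at most $\exp(Cs^{1/80}\log s)$ such pairs. By \eqref{few}, the expectation of the sum is at most
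\[
\sum_{s>2r}2\exp\bigl(Cs^{1/80}\log s-(s/2)^{1/10}\bigr)\le Ce^{-r^\gamma}.
\]
This proves \eqref{main2}.

By the Borel--Cantelli lemma, almost surely the supremum in \eqref{main2} is at most $e^{-r^\gamma/2}$ for all large $r$. Since $Q_{2r}$ has finite rank on $\cF_N$, every orbit $\{e^{-itH}\chi_I(H)\phi_X\}_t$ is precompact. By the RAGE theorem the spectrum in $I$ is pure point. The eigenvectors $\chi_{\{E\}}(H)\phi_X$, $E\in I$, are then complete in $\operatorname{Ran}\chi_I(H)$. Their decay is the case $f=\chi_{\{E\}}$ of the same bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We may take $R$ large. By \eqref{Lif}, $\eps_\La\ge E_*R^{-1/80}$ outside an event of probability $Ce^{-R^\gamma}$. In that case \eqref{lower} shows that the sectors with $N>R^{1/80}$ have no spectrum in $I$.

The other sectors contain $n\le\exp(CR^{3/200})$ configurations in total. Outside an event of probability $n^2e^{-R^{1/10}}$, the bound \eqref{cor} holds for all pairs at distance at least $R$. Given $\psi$, choose $X$ with $|\psi(X)|^2\ge1/n$. The sum in the theorem is then at most $n^2e^{-2R^{1/10}}\le e^{-R^{1/10}}$.
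\end{proof}

\section{Combes--Thomas bounds}\label{sec:CT}

\begin{proof}[Proof of Theorem~\ref{thm:CT}]
Let $F(X)$ be the distance from $z$ to the nearest particle of $X$. A hop changes $F$ by at most one. The real part of $K=e^{-\eta F}H_{\La,N}e^{\eta F}$ has entries
\[
\scal{\phi_X,H\phi_Y}\cosh\bigl(\eta(F(X)-F(Y))\bigr).
\]
Since $\cosh\eta-1\le\eta^2$, it differs from $H_{\La,N}$ by at most $2dN\eta^2\le N\eps/4$ in norm. By \eqref{lower}, $\operatorname{Re}K\ge\frac34N\eps$. Now $F=0$ on the range of $\Pi_z$, and $F>L$ on the range of $P_{z,L}$. Hence
\begin{equation}\label{semi}
\norm{\Pi_ze^{-sH_{\La,N}}P_{z,L}}\le e^{-\eta L}e^{-\frac34sN\eps}\quad\text{for }s\ge0.
\end{equation}
Multiplying by $e^{sE}$ and integrating over $s$ gives \eqref{CT1}.

For (ii), put $\Psi=\chi_I(H_{\La,N})$ and $\Gamma=Q_DH_{\La,N}(1-Q_D)$. The function
\[
s\mapsto e^{-sH_{D,N}}Q_De^{sH_{\La,N}}\Psi
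\]
tends to zero as $s\to\infty$, because $N\eps>E_*$. Integrating its derivative, we obtain
\[
Q_A\Psi=-\int_0^\infty Q_Ae^{-sH_{D,N}}\,\Gamma\,e^{sH_{\La,N}}\Psi\,ds.
\]
Every configuration in the range of $\Gamma$ has a particle at a site $w\in D$ adjacent to $\La\setminus D$. Such a site has distance at least $L+1$ from $A$, so $Q_A\le P_{w,L}$. By the adjoint of \eqref{semi} and by \eqref{hop}, the integrand has norm at most $2dN|D|e^{-\eta L}e^{-sN\eps/4}$. The factor $N$ cancels on integration, which gives \eqref{CT2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Lif}]
Let $\delta=1/(2\norm\rho_\infty)$, so that $\P\{\omega_x<\delta\}\le\frac12$. Partition $\Z^d$ into segments $J$ of $\ell$ consecutive sites in the first coordinate direction. Let $\mathcal E_J(f)$ be the sum of $|f(x)-f(y)|^2$ over the bonds of $J$. If $J$ contains a site $y$ with $\omega_y\ge\delta$, then
\[
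\sum_{x\in J}|f(x)|^2\le2\ell|f(y)|^2+2\ell^2\mathcal E_J(f)\le c_0^{-1}\ell^2\bigl(\mathcal E_J(f)+\lambda\omega_y|f(y)|^2\bigr),
\]
where $c_0=\frac12\min\{1,\lambda_0\delta\}$. Outside an event of probability $|\La|2^{-\ell}$, every segment meeting $\La$ contains such a site, and then $\eps_\La\ge c_0\ell^{-2}$. Take $\ell=\lfloor\sqrt{c_0/\eps}\rfloor$ and $c=\sqrt{c_0}\log2$. If $\ell=0$, the right side of \eqref{Lif} exceeds one.
\end{proof}

\section{Wegner estimate}\label{sec:Weg}

Raising the potential on a set by a constant shifts an energy in proportion to the number of particles in that set. This was used to compare eigenvalues in \cite{Ch,CS2}. We combine it with a count of the zeros of a determinant, in the spirit of the treatment of non-monotone models in \cite{ETV}. No regularity of $\rho$ beyond boundedness is then needed.

\begin{lemma}\label{lem:Weg}
Let $A\subset\Z^d$ be finite, and let $K=K_0+\lambda\sum_{x\in A}\omega_xK_x$, where all matrices are Hermitian of size $n$. Assume that $K_0$ depends only on $(\omega_x)_{x\notin A}$, that the $K_x$ are deterministic, and that $\sum_{x\in A}K_x$ is a scalar of modulus at least one. Then
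\[
\P\{\dist(0,\sigma(K))\le\delta\}\le2\lambda^{-1}\norm\rho_\infty|A|^2n\,\delta.
\]
\end{lemma}

\begin{proof}
Suppose $K$ has an eigenvalue in $[-\delta,\delta]$, with eigenprojection $P$. Since $\sum_xPK_xP$ has norm at least one, $\norm{PK_xP}\ge1/|A|$ for some $x\in A$.

Fix $x$ and all variables other than $t=\omega_x$. Label the eigenvalues of $K$ as real analytic functions $e_1(t),\dots,e_n(t)$. At a given eigenvalue, the derivatives of the branches passing through it are the eigenvalues of $\lambda PK_xP$ on $\operatorname{Ran}P$. It therefore suffices to bound the Lebesgue measure of
\[
\{t:\ |e_i(t)|\le\delta\text{ and }|e_i'(t)|\ge\lambda/|A|\text{ for some }i\}.
\]
This measure is at most
\[
\frac{|A|}\lambda\sum_i\int|e_i'(t)|\,\chi_{[-\delta,\delta]}(e_i(t))\,dt=\frac{|A|}\lambda\int_{-\delta}^\delta\#\{(i,t):e_i(t)=s\}\,ds.
\]
For all but finitely many $s$, the function $\prod_i(e_i(t)-s)=\det(K-s)$ is a nonzero polynomial in $t$ of degree at most $n$. The last integrand is then at most $n$. Multiply by $\norm\rho_\infty$ and sum over $x$.
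\end{proof}

In particular, for $N\ge1$ we may take $A=\La$ and $K_x=n_x$, which gives
\begin{equation}\label{Weg}
\P\bigl\{\norm{G_{\La,N}(E)}\ge\delta^{-1}\bigr\}\le2\lambda^{-1}\norm\rho_\infty|\La|^2(q|\La|)^N\delta.
\end{equation}
The same bound holds if any deterministic Hermitian operator is added to $H_{\La,N}$.

\section{Multiscale analysis}\label{sec:MSA}

Fix $\lambda_0>0$ and let $\lambda\ge\lambda_0$. In this section, \emph{large} means larger than a threshold that depends only on $d,q,u_0,\rho,\lambda_0$. The threshold does not depend on $E_*$ or on $\lambda$.

\subsection{Cuts}

Let $M\in\N$, and let $\La,N,z,E$ be as in $\mathsf P(M)$. Put
\[
L=\lfloor\sqrt M\rfloor,\qquad\ell=2NL,\qquad r_k=2(k-1)L,\qquad\cR=e^{2M^\zeta}.
\]
For large $M$ we have $(2\ell+1)^d\le M^d$. Every sector with at most $N$ particles in a subset of $\La$ has dimension at most
\begin{equation}\label{dim}
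(q|\La|)^N\le\exp(CM^{1/20}).
\end{equation}

A \emph{cut} is a triple $(\La',y,k)$ with $y\in\La'\subset\La$ and $1\le k\le N$. It splits $\La'$ into
\[
\Lin=\La'\cap B_{r_{k+1}}(y)\subset B_\ell(y),\qquad\Lout=\La'\setminus\Lin.
\]
We identify $\cF_{\La'}$ with $\cF_{\Lin}\otimes\cF_{\Lout}$. For fermions this is done by ordering the inner modes first. The \emph{decoupled Hamiltonian} $\widehat H$ of the cut is the restriction of $H_{\Lin}\otimes1+1\otimes H_{\Lout}$ to $\cF_{\La',N}$. We call the cut \emph{good} if
\begin{equation}\label{good}
\norm{\Pi_wG_{\Lin,k}(E-E')P_{w,L}}\le e^{-\sqrt L}\quad\text{for all }w\in\Lin\text{ and }E'\in\sigma(H_{\Lout,N-k}).
\end{equation}
This depends only on the random variables in $\La'$. By \eqref{lower}, all the energies $E-E'$ are at most $E_*$.

\begin{proposition}\label{prop:step}
Let $M$ be large. Suppose that for all $\La,N,E$ as in $\mathsf P(M)$, and for every cut,
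\begin{equation}\label{cond}
\P\bigl\{\text{the cut is not good}\ \big|\ (\omega_x)_{x\notin\Lin}\bigr\}\le M^{-d-2}.
\end{equation}
Then $\mathsf P(M)$ holds.
\end{proposition}

The proof rests on the following deterministic lemma.

\begin{lemma}\label{lem:rec}
Let $M$ be large and $y\in\La'\subset\La$. Suppose that the cuts $(\La',y,k)$, $1\le k\le N$, are good. Suppose also that $H_{\La',N}$ and the decoupled Hamiltonians of these cuts have resolvents at $E$ of norm at most $\cR$. Then
\[
\norm{\Pi_yG_{\La',N}(E)P_{y,\ell}}\le e^{-\frac34\sqrt L}.
\]
\end{lemma}

\begin{proof}
Write $G=G_{\La',N}(E)$ and $P=P_{y,\ell}$. Let $\Xi_k$ project onto the configurations with at least $k$ particles in $B_{r_k}(y)$, and put
\[
b_k=\norm{\Xi_kGP}.
\]
We have to estimate $b_1$, and we know that $b_{N+1}=0$.

Fix $k\le N$, consider the cut $(\La',y,k)$, and let $\widehat G=(\widehat H-E)^{-1}$. The projection $\Theta=\Xi_k(1-\Xi_{k+1})$ selects the configurations with exactly $k$ particles in $\Lin$, all of them in $B_{r_k}(y)$. Clearly $b_k\le b_{k+1}+\norm{\Theta GP}$.

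We decompose
\[
H_{\La',N}-\widehat H=\Gamma_++\Gamma_-+W.
\]
Here $\Gamma_+$ moves a particle into $\Lin$, $\Gamma_-$ moves a particle out of $\Lin$, and $W$ is the interaction between $\Lin$ and $\Lout$. The operator $\widehat G$ preserves the number of particles in $\Lin$. This number is $k\ge1$ on $\operatorname{Ran}\Theta$ and zero on $\operatorname{Ran}P$, so $\Theta\widehat GP=0$. For the same reason $\Theta\widehat G\Gamma_-=\Theta\widehat G\Gamma_-\Xi_{k+1}$. The resolvent identity now gives
\begin{equation}\label{res}
\norm{\Theta GP}\le2dN\cR\,b_{k+1}+\cR\,\|\Theta\widehat G(\Gamma_++W)\|.
\end{equation}

Let $S=\{w\in\Lin:|w-y|>r_k+L\}$ be the outer layer of $\Lin$. Then $\Gamma_+=\Pi_S\Gamma_+$. If no particle is in $S$, every inner particle is at distance more than $L$ from $\Lout$. Hence, by \eqref{decay},
\[
\norm{W}\le u_0N^2,\qquad\norm{(1-\Pi_S)W}\le u_0N^2e^{-\sqrt L}.
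\]
For $w\in S$, the balls $B_L(w)$ and $B_{r_k}(y)$ are disjoint. Diagonalizing $H_{\Lout,N-k}$ and using the adjoint of \eqref{good}, we get $\|\Theta\widehat G\Pi_w\|\le e^{-\sqrt L}$. Consequently
\[
\|\Theta\widehat G(\Gamma_++W)\|\le\bigl(M^d(2dN+u_0N^2)+u_0N^2\cR\bigr)e^{-\sqrt L}\le\cR^2e^{-\sqrt L}.
\]

Inserting this in \eqref{res}, we obtain for large $M$
\[
b_k\le\cR^2b_{k+1}+\cR^3e^{-\sqrt L}.
\]
Iteration gives $b_1\le\cR^{2N+2}e^{-\sqrt L}$. Finally, $\log\cR^{2N+2}\le8M^{3/20}\le\frac14\sqrt L$ for large $M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $J=\lfloor M/(\ell+2)\rfloor$, so that $J\ge\frac15M^{1/2-\kappa}$ for large $M$. For $0\le j\le J$ put
\[
R_j=j(\ell+2),\qquad\La_j=\La\setminus B_{R_j}(z),\qquad\partial_j=\{y\in\La_j:|y-z|=R_j+1\}.
\]
Write $G_j=G_{\La_j,N}(E)$, extended by zero, and $P=P_{z,M}$. For $j<J$ we have $|\partial_j|\le(2M+1)^d$, and
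\begin{equation}\label{incl}
B_\ell(y)\subset B_{R_{j+1}-1}(z)\quad\text{for all }y\in\partial_j.
\end{equation}
We say that the \emph{shell} $j<J$ is good if all cuts $(\La_j,y,k)$ with $y\in\partial_j$ and $1\le k\le N$ are good.

\emph{Most shells are good.} The indicator $\xi_j$ of the event that shell $j$ is not good depends only on the variables in $\La_j$. By \eqref{incl}, the inner set of each of its cuts is disjoint from $\La_{j+1}$. So \eqref{cond} gives
\[
\E\bigl(\xi_j\ \big|\ (\omega_x)_{x\in\La_{j+1}}\bigr)\le N(2M+1)^dM^{-d-2}\le e^{-4}.
\]
The sets $\La_j$ decrease. Conditioning successively, we see that any $p$ given shells all fail to be good with probability at most $e^{-4p}$. Hence at least $J/2$ shells are good, outside an event of probability
\[
2^Je^{-2J}\le\tfrac12e^{-M^\zeta}.
\]

\emph{There are no resonances.} Consider $H_{\La,N}$, the operators $H_{\La_j,N}$, and the decoupled Hamiltonians of all the cuts above. Their number is polynomial in $M$. By \eqref{Weg} and \eqref{dim}, their resolvents at $E$ all have norm at most $\cR$, outside an event of probability
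\[
\exp(CM^{1/20}-2M^\zeta)\le\tfrac12e^{-M^\zeta}.
\]
From now on we work outside both exceptional events.

\emph{The shells contribute multiplicatively.} For $j+1<J$ put $\Gamma_{j+1}=(Q_{\La_j}-Q_{\La_{j+1}})HQ_{\La_{j+1}}$. The geometric resolvent identity reads
\[
G_jQ_{\La_{j+1}}=G_{j+1}-G_j\Gamma_{j+1}G_{j+1}.
\]
The operator $\Gamma_{j+1}$ moves one particle from $\partial_{j+1}$ to distance $R_{j+1}$ from $z$, so
\[
\Gamma_{j+1}=P_{z,R_{j+1}-1}\Gamma_{j+1}\Pi_{\partial_{j+1}}.
\]
Moreover $P=Q_{\La_{j+1}}P$ on $\cF_\La$, and $\Pi_{\partial_j}G_{j+1}=0$. Setting
\[
t_j=2dN\norm{\Pi_{\partial_j}G_jP_{z,R_{j+1}-1}},
\]
we conclude that $\norm{\Pi_{\partial_j}G_jP}\le t_j\norm{\Pi_{\partial_{j+1}}G_{j+1}P}$. The same identity for the pair $\La_0\subset\La$ gives
\[
\norm{\Pi_zG_{\La,N}(E)P}\le2dN\cR\norm{\Pi_{\partial_0}G_0P}.
\]
Since $R_J\le M$, we also have $2dN\norm{\Pi_{\partial_{J-1}}G_{J-1}P}\le t_{J-1}$. Altogether,
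\[
\norm{\Pi_zG_{\La,N}(E)P}\le\cR\prod_{j=0}^{J-1}t_j.
\]

For every shell, $t_j\le2dN\cR\le e^{\sqrt L/8}$. For a good shell, \eqref{incl} and Lemma~\ref{lem:rec} give
\[
t_j\le2dN(2M+1)^de^{-\frac34\sqrt L}\le e^{-\sqrt L/2}.
\]
Therefore, for large $M$,
\[
\norm{\Pi_zG_{\La,N}(E)P}\le\cR\,e^{-\frac14J\sqrt L+\frac1{16}J\sqrt L}\le e^{-\frac18J\sqrt L}\le e^{-\sqrt M}.\qedhere
\]
\end{proof}

\subsection{The Induction}

\begin{lemma}\label{lem:ind}
Let $L_0$ be large and $L_0\ge(2E_*)^{80}$. If $\mathsf P(L)$ holds for $L_0\le L\le L_0^2$, then it holds for all $L\ge L_0$.
\end{lemma}

\begin{proof}
Let $M>L_0^2$ and $L=\lfloor\sqrt M\rfloor$. Then $L_0\le L<M$, so by induction we may assume $\mathsf P(L)$. We verify \eqref{cond} for a cut $(\La',y,k)$. After conditioning on the variables outside $\Lin$, the energies $E-E'\le E_*$ in \eqref{good} are fixed. Their number is bounded by \eqref{dim}.

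Suppose first that $k\le L^\kappa$. Since $|\Lin|\le M^d\le e^{L^\kappa}$, we may apply $\mathsf P(L)$ for each $w$ and each $E'$. The cut fails to be good with conditional probability at most
\[
M^d\exp\bigl(CM^{1/20}-L^{1/8}\bigr)\le M^{-d-2},
\]
because $\frac1{20}<\frac1{16}$.

Suppose now that $k>L^\kappa$, and put $\eps=L^{-\kappa/2}$. Then $k\eps\ge L^{1/80}\ge2E_*$. If $\eps_{\Lin}\ge\eps$, then \eqref{CT1} bounds all the norms in \eqref{good} by
\[
4\exp\bigl(-L^{1-\kappa/4}/\sqrt{8d}\bigr)\le e^{-\sqrt L}.
\]
By \eqref{Lif}, the opposite event has probability at most $2M^d\exp(-cL^{\kappa/4})\le M^{-d-2}$.

Proposition~\ref{prop:step} now yields $\mathsf P(M)$.
\end{proof}

\subsection{The Initial Scales}

\begin{proof}[Proof of Theorem~\ref{thm:MSA}]
In each regime we verify the hypotheses of Lemma~\ref{lem:ind}.

(a) Take $\lambda_0=\lambda$, choose $L_0$ large, and set $E_0=1/(2L_0)$. For $L_0\le L\le L_0^2$ put $\eps=L^{-1/2}$, so that $\eps\ge2E_*$. If $|\La|\le e^{L^\kappa}$, then $\eps_\La\ge\eps$ outside an event of probability
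\[
2\exp(L^\kappa-cL^{1/4})\le e^{-L^\zeta}.
\]
In that case \eqref{CT1} bounds the norm in \eqref{PL} by $4\sqrt L\exp(-L^{3/4}/\sqrt{8d})\le e^{-\sqrt L}$.

(b) Take $\lambda_0=1$ and $L_0=\lceil(2E_*)^{80}\rceil$, which is large when $\lambda$ is large. We verify \eqref{cond} directly for $L_0\le M\le L_0^2$. Put $\eps=3E_*\ge1$. If $\lambda\omega_x\ge\eps$ throughout $\Lin$, then $\eps_{\Lin}\ge\eps$, and the cut is good by \eqref{CT1}. The opposite event has probability at most $3\norm\rho_\infty M^dE_*/\lambda$. This is at most $M^{-d-2}$ provided $\lambda\ge M^{2d+3}E_*$. The last condition holds for large $\lambda$, since
\[
M^{2d+3}E_*\le CE_*^{320d+481}\le C\lambda^{801/900}.
\]
Proposition~\ref{prop:step} gives $\mathsf P(M)$ on the required range.

(c) Take $\lambda_0=\lambda$ and $u_0\le1$. Let $H^0$ be $H_{\La,N}$ with $U=0$, and let $G^0$ be its resolvent. Define
\[
\tau=\sum_{x\in\La\setminus B_L(z)}\sup_t\bigl|\scal{\delta_z,e^{-ith_\La}\delta_x}\bigr|.
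\]
By \eqref{onep}, $\tau\le e^{-mL/4}$ outside an event of probability $Ce^{-mL/4}$. The free dynamics satisfies
\[
a_{z,\sigma}e^{-itH^0}=e^{-itH^0}\sum_x\scal{\delta_z,e^{-ith_\La}\delta_x}a_{x,\sigma},
\]
where $H^0$ on the right acts on $N-1$ particles. The terms with $x\in B_L(z)$ annihilate $\operatorname{Ran}P_{z,L}$. Since $\Pi_z\le n_z$, it follows that $\|\Pi_ze^{-itH^0}P_{z,L}\|\le\sqrt N\tau$ for all $t$. With $\delta=e^{-L^{3/4}}$, integration over $t$ gives
\[
\norm{\Pi_zG^0(E+i\delta)P_{z,L}}\le\sqrt N\tau/\delta.
\]

By \eqref{Weg}, both $\norm{G_{\La,N}(E)}$ and $\norm{G^0(E)}$ are at most $e^{2L^\zeta}$, outside an event of probability $\exp(CL^{1/20}-2L^\zeta)$. Also $\norm{G^0(E+i\delta)}\le\norm{G^0(E)}$. Outside the two exceptional events, the resolvent identity gives
\[
\norm{\Pi_zG_{\La,N}(E)P_{z,L}}\le\sqrt N\,e^{-mL/4+L^{3/4}}+e^{4L^\zeta}(\delta+u_0N^2).
\]
Choose $L_0\ge(2E_*)^{80}$ large, depending also on $C_1$ and $m$. Then choose $u_*\le1$ so small that $u_*L^{2\kappa}\le e^{-L^{3/4}}$ for all $L\le L_0^2$. This gives \eqref{PL} for $L_0\le L\le L_0^2$.
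\end{proof}

\section{Eigencorrelators}\label{sec:cor}

We pass from a fixed energy to an interval as in \cite{ETV} and \cite[Section~7]{EKS}. In place of two distant boxes, we compare two sectors that differ in the number of particles in one region.

\begin{proof}[Proof of Theorem~\ref{thm:cor}]
Let $L=\lfloor R/(10N)\rfloor$. For large $R$ we have $L\ge\frac1{20}R^{79/80}$. Hence $N\le L^\kappa$, and $\mathsf P(L)$ holds by Theorem~\ref{thm:MSA}.

\emph{Two sectors.} Let $Z$ be the set of sites occupied in $X$ or in $Y$. Join two sites of $Z$ when their distance is at most $2L+3$. Each connected component has diameter at most $(2N-1)(2L+3)<R$. Since $\dist_S(X,Y)\ge R$, some component $Z_0$ contains different numbers $k_X\ne k_Y$ of particles of $X$ and of $Y$. Put
\[
D=\La\cap[Z]_{L+1},\qquad A=\La\cap[Z_0]_{L+1}.
\]
No bond joins $A$ to $D\setminus A$, so $H_{D,N}$ commutes with $\sum_{x\in A}n_x$. Let $H^X$ and $H^Y$ be its restrictions to the eigenspaces with eigenvalues $k_X$ and $k_Y$. These contain $\phi_X$ and $\phi_Y$, respectively. We have
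\[
|D|\le2N(2L+3)^d\le e^{L^\kappa},\qquad n:=\dim\cF_{D,N}\le\exp(CL^\kappa\log L).
\]

Put $\vartheta=e^{-L^\zeta/8}$. Apply Lemma~\ref{lem:Weg} to $K=H^X\otimes1-1\otimes H^Y$, for which $\sum_{x\in A}K_x=k_X-k_Y$. Outside an event of probability $C|D|^2n^2\vartheta$, we obtain
\begin{equation}\label{sep}
\dist\bigl(\sigma(H^X),\sigma(H^Y)\bigr)>2\vartheta.
\end{equation}

\emph{All energies at once.} Let $\partial D$ be the set of sites of $D$ adjacent to $\La\setminus D$, and define
\[
g_X(E)=\max_{w\in\partial D}\norm{\Pi_w(H^X-E)^{-1}\phi_X},
\]
with $g_X=0$ if $\partial D$ is empty. Define $g_Y$ in the same way. Every $w\in\partial D$ has distance at least $L+1$ from $Z$, so $P_{w,L}\phi_X=\phi_X$. By $\mathsf P(L)$ and Fubini's theorem, the set
\[
\{E\in[-1,E_*]:g_X(E)>e^{-\sqrt L}\}
\]
has expected Lebesgue measure at most $(E_*+1)|D|\vartheta^8$. Outside an event of probability $C|D|\vartheta^4$, this set and the corresponding set for $Y$ both have measure less than $\vartheta^4$. Assume this, and assume \eqref{sep}.

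Let $E\in I$ satisfy $\dist(E,\sigma(H^X))>\vartheta$. Pick $E'\in[E-\vartheta^4,E]$ with $g_X(E')\le e^{-\sqrt L}$. Then $\dist(E',\sigma(H^X))\ge\vartheta/2$, and the resolvent identity gives
\begin{equation}\label{gX}
g_X(E)\le e^{-\sqrt L}+2\vartheta^2\le3\vartheta^2.
\end{equation}
The same holds with $Y$ in place of $X$. By \eqref{sep}, every $E\in I$ is at distance more than $\vartheta$ from at least one of the two spectra.

\emph{Summation over eigenvectors.} Let $H_{\La,N}\psi=E\psi$, with $E\in I$ and $\dist(E,\sigma(H^X))>\vartheta$. With $\Gamma=Q_DH_{\La,N}(1-Q_D)$ we have $(H_{D,N}-E)Q_D\psi=-\Gamma\psi$. Hence
\[
\psi(X)=-\scal{(H^X-E)^{-1}\phi_X,\Gamma\psi}.
\]
Only configurations with a particle in $\partial D$ contribute to this inner product. By \eqref{gX},
\[
|\psi(X)|\le3\vartheta^2\sum_{X'}\bigl|\scal{\Gamma^*\phi_{X'},\psi}\bigr|,
\]
where $X'$ runs over the $n$ configurations of $N$ particles in $D$. Multiply by $|\psi(Y)|$ and sum over those members of the orthonormal family whose eigenvalues are of this kind. By the Cauchy--Schwarz and Bessel inequalities and \eqref{hop}, the result is at most $6dNn\vartheta^2$. The remaining members are treated by exchanging $X$ and $Y$. Thus
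\[
\sum_\psi|\psi(X)\psi(Y)|\le12dNn\vartheta^2
\]
outside an event of probability $C|D|^2n^2\vartheta$.

Since $\kappa<\zeta$, both quantities are at most $e^{-L^\zeta/9}$ for large $R$. Finally, $L\ge\frac1{20}R^{79/80}$ implies $L^\zeta/9\ge R^{1/10}$ for large $R$. This proves Theorem~\ref{thm:cor}.
\end{proof}

\end{document}
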